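\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pl}{\preccurlyeq}

\begin{document}

\title{Collapse from Modulational Instability\\
for the Cubic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that plane waves of the focusing cubic Schr\"odinger equation on
$\R^d$ are strongly unstable for every $d\geq2$, including the mass-critical
case $d=2$. That is, there are smooth compactly supported perturbations,
arbitrarily small in any Sobolev norm, that blow up in finite time. First, we
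construct a solution of the Euler system with negative pressure which leaves
the constant state and gathers a positive mass at a point. Second, we correct
it to a solution of the Schr\"odinger equation, using a right inverse of the
linearized operator that is polynomially bounded for suitable values of the
semiclassical parameter. A localized virial estimate then gives the blow-up.
\end{abstract}

\section{Introduction}

A uniform wave in a self-focusing medium is unstable to long modulations.
Bespalov and Talanov (\cite{BT}) found this in 1966 and used it to explain
why a wide laser beam breaks into filaments. The same mechanism acts in water
waves, plasmas and attractive condensates; see the review \cite{ZO} and the
books \cite{Fibich,SS}. In two or more dimensions the accepted picture has two
stages: a weak ripple grows to finite size, and then part of the wave
collapses.

The first stage is well understood. Nonlinear modulational instability, in the
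sense of escape from a fixed neighborhood, was proved by Jin, Liao and Lin
(\cite{JLL}) for periodic waves of many dispersive models and by Chen and Su
(\cite{CS}) for Stokes waves. See also \cite{Munoz} for Schr\"odinger breathers
on a constant background. In one dimension the cubic equation is integrable,
and Biondini and Mantzavinos (\cite{BM}) showed under spectral assumptions that
the instability ends in bounded oscillations.

The second stage is well understood for solutions that vanish at infinity.
Negative energy forces blow-up for finite variance (\cite{Glassey}) and for
radial data (\cite{OT}), and these restrictions were recently removed in a range
that includes the cubic equation for $d=2,3$ (\cite{LiuYang,Liu}). Ground
states are unstable by blow-up (\cite{BC}). On a nonzero background, collapse is
seen numerically (e.g.\ \cite{KS}). However, we know of no proof that the first
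stage can lead to the second for the cubic equation in any dimension. In this
paper we give a proof for all $d\geq2$.

After removing the phase of the plane wave, the equation is
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\Delta u+(|u|^2-1)u=0,\qquad x\in\R^d,
\end{equation}
and the wave is $u\equiv1$. For $s>d/2$ the space $H^s$ is an algebra, so
(\ref{nls}) is locally well-posed in $1+H^s$. Let $T^*(w_0)$ be the forward
lifespan of the solution with $u(0)=1+w_0$. If $T^*<\infty$, the tame product
estimate gives $\limsup_{t\uparrow T^*}\|u(t)\|_{L^\infty}=\infty$.

\begin{definition}
The plane wave is strongly unstable in $H^s$ if every neighborhood of $0$ in
$H^s(\R^d)$ contains some $w_0$ with $T^*(w_0)<\infty$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq2$, let $s>d/2+2$ be an integer, and let $\gamma>0$. For every
sufficiently small $\delta>0$ there is a radial $w_0\in C_c^\infty(\R^d)$ with
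\[
\|w_0\|_{H^s}<\delta,\qquad T^*(w_0)\leq\delta^{-\gamma}.
\]
The same bounds hold on a neighborhood of $w_0$ in $H^s_{\rm rad}$. In
particular, the plane wave is strongly unstable in every $H^s$, $s>d/2$.
\end{theorem}

\begin{remark}
Gronwall's inequality gives $T^*\geq c|\ln\delta|$ for all data of size
$\delta$. We do not know whether this lower bound is attained. We make no claim
about generic perturbations or about the blow-up rate.
\end{remark}

We now describe the main steps of the proof. The usual virial argument does
not apply near $u=1$. The mass is infinite, the renormalized variance
$\int|x|^2(|u|^2-1)$ has no sign, and the region outside any cut-off is itself
unstable. So we follow one solution far into the nonlinear regime. We use the
rescaled equation
\begin{equation}\label{hnls}
i\hbar\partial_tu+\tfrac{\mu}{2}\Delta u+(|u|^2-1)u=0,\qquad\mu=\hbar^2\ll1 .
\end{equation}
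For $u=\sqrt\rho\,e^{i(S-t)/\hbar}$ it reads
\begin{equation}\label{madelung}
\rho_t+\operatorname{div}(\rho\nabla S)=0,\qquad
S_t+\tfrac12|\nabla S|^2-\rho=\mu\frac{\Delta\sqrt\rho}{2\sqrt\rho}.
\end{equation}
When $\mu=0$ this is the Euler system with pressure $-\rho^2/2$. It is elliptic
in space-time, which is the long-wave form of modulational instability. Its
collapsing solutions were used by Talanov (\cite{Talanov}) and by Zakharov and
Kuznetsov (\cite{ZK}) as formal models of self-focusing. For the defocusing
equation, where the Euler system is hyperbolic, blow-up was obtained from Euler
profiles in \cite{MRRS}.

The first step is to connect the constant state to a collapse. There is a
family of self-similar solutions, indexed by the rate $\theta\in(0,d]$ at which
the contracting core loses mass. The value $\theta=d$ gives the constant state.
We let $\theta$ decrease slowly from $d$ to $0$ and solve outward from the axis
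$x=0$ in spaces of analytic functions, with a norm of the type used by Chemin
(\cite{Chemin}). As $\theta\to0$ a near vacuum forms around the core and the
ellipticity degenerates. We find weights in which the estimates stay uniform.
This limit is what allows us to treat $d=2$, where the effective semiclassical
parameter does not decrease as the core contracts. Our approximation requires
$\theta\gg\hbar^{4/7}$, our virial estimate requires $\theta\ll\hbar^{1/2}$, and
we pass from one to the other at $\theta\approx\hbar^{5/9}$.

The second step is to find an exact solution. As in Grenier's method
(\cite{Grenier}; see \cite{JLL} for modulational instability), we build
approximate solutions of high order. Here the linearized flow may grow like
$e^{c/\hbar}$, so an error $O(\hbar^N)$ cannot be controlled from given
initial data. We use instead a right inverse with no prescribed data. The
linearized operator is symmetric and, on its approximate kernel, monotone in
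$\mu$. Hence it has a polynomially bounded right inverse for some $\mu$.
Avoiding resonances by monotonicity in the small parameter is an idea of
Malchiodi and Montenegro (\cite{MM}) for elliptic problems. We also use two
devices from \cite{JLL}: recovering the energy norm from the $L^2$ norm by the
Hamiltonian, and estimating the linear flow in negative norms by duality. The
last step adapts the radial virial estimate of Ogawa and Tsutsumi (\cite{OT})
to the infinite background.

Section 2 studies the self-similar profiles, and Section 3 constructs the
approximate solutions. The linearized equation is treated in Section 4 and the
blow-up criterion in Section 5. Theorem \ref{main} is proved in Section 6 and
applied to general plane waves in Section 7.

\section{The Euler system with negative pressure}

We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ if also $B\lesssim A$.
In this section and in Lemma \ref{ck}, constants depend only on $d$ unless
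indicated. Put $\nu=d/2$, $r=|x|$ and $q=r^2/2$.

Given a function $\theta(\sigma)\in(0,d]$, define
\[
a=\frac{d-\theta}{\nu+1},\qquad b=2-a,\qquad\text{so that}\quad
\theta=\nu b-a,\quad b_d:=\frac4{d+2}<b\leq2 .
\]
Let $h>0$ solve $h'=ah$, and let $\tau=e^{-\sigma}$, $\Lambda=\tau^2h$. Then
$\Lambda'=-b\Lambda$ and $(h\Lambda^\nu)'=-\theta h\Lambda^\nu$. We use the
coordinates
\begin{equation}\label{chart}
t=-\tau(\sigma)(1-z),\qquad q=\Lambda(\sigma)z,\qquad(\sigma,z)\in\R\times[0,1].
\end{equation}
They cover $\{t\leq0,\ q\geq0\}\setminus\{0\}$ exactly once, since
$|t|/\tau+q/\Lambda$ increases strictly from $0$ to $\infty$ with $\sigma$.
We have
\begin{equation}\label{fields}
\tau\partial_t=\frac{bz\partial_z+\partial_\sigma}{1-z+bz},\qquad
\Lambda\partial_q=\frac{(1-z)\partial_z-\partial_\sigma}{1-z+bz}.
\end{equation}

For functions $R,p,g$ of $(\sigma,z)$, set
\begin{equation}\label{alg}
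\begin{gathered}
U=b+2(1-z)p,\qquad j=RU,\qquad B=(1-z)(R-zp^2+g)-bzp,\\
F_1=R(1-2zp),\qquad F_2=p+R-zp^2+g,\qquad D=zU^2+2(1-z)^2R .
\end{gathered}
\end{equation}
Let $\A F(z)=\int_0^1x^{\nu-1}F(xz)\,dx$ and $\I F(z)=\int_0^zF$. Our basic
system for $(R,p)$, with $g$ given, is
\begin{equation}\label{sys}
j=(\theta-\partial_\sigma)\A F_1,\qquad B=1+(\partial_\sigma+a-1)\I F_2 .
\end{equation}
Given a solution, put
\[
\rho=hR,\qquad S=S_0(\sigma)+\tau h\,\I F_2,\qquad M=h\Lambda^\nu z^\nu\A F_1,
\]
where $S_0'=\tau h$. Then $M_z=h\Lambda^\nu z^{\nu-1}F_1$,
$M_\sigma=-h\Lambda^\nu z^\nu j$, $S_z=\tau hF_2$ and $S_\sigma=\tau hB$. By
(\ref{fields}),
\[
S_q=p/\tau,\quad S_t=h(R-zp^2+g),\quad M_q=q^{\nu-1}\rho,\quad
M_t=-2q^\nu\rho S_q .
\]
Thus $(\rho,S)$ solves the forced radial Euler system
\begin{equation}\label{euler}
\rho_t+2q^{1-\nu}(q^\nu\rho S_q)_q=0,\qquad S_t+qS_q^2-\rho=hg,
\end{equation}
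whose left sides are those of (\ref{madelung}).

We first take $\theta$ constant and $g=0$.

\begin{lemma}\label{profile}
For each constant $\theta\in(0,d]$, the system (\ref{sys}) with $g=0$ has a real
analytic solution $(R_\theta,p_\theta)(z)$ on $[0,1)$, equal to $(1,0)$ when
$\theta=d$. There is $z_0\in(0,\frac12)$ such that, uniformly in $\theta$:

(a) $-C\leq p_\theta\leq0$, $\ \theta\lesssim R_\theta\lesssim1$,
$\ \theta\lesssim U_\theta\lesssim1$, and $R_\theta U_\theta\approx\theta$;

(b) $R_\theta\approx1$ on $[0,z_0]$, $R_\theta\approx\theta$ on $[1-z_0,1)$, and
$R_\theta(z)\lesssim R_\theta(z')$ for $z'\leq z$;

(c) $D_\theta\gtrsim R_\theta+\theta^{2/3}$ and
$\int_0^1(zD_\theta)^{-1/2}dz\lesssim1$.
\end{lemma}

\begin{proof}
Step 1 (near the axis). At $z=0$, (\ref{alg}) gives $R=B$ and $2p=j/B-b$. So
for $|z|$ small, $|j|\leq3$ and $|B-1|\leq\frac12$, the pair $(R,p)$ is a bounded
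holomorphic function of $(z,j,B)$, and $\partial_jF_1=O(z)$. On holomorphic
functions in $|z|<c$ use the norm $\sup|j|+c^{-1/2}\sup|B|$. The map
\[
(j,B)\mapsto(\theta\A F_1,\ 1+(a-1)\I F_2)
\]
moves $(\theta/\nu,1)$ by $O(\sqrt c)$ and has Lipschitz constant $O(\sqrt c)$ on
the unit ball around this point. This gives a solution on a disc independent of
$\theta$, on which $j/\theta$ and $B$ are bounded. It has $R(0)=1$,
$U(0)=\theta/\nu$ and $p(0)=-a/d$. For $\theta=d$ it is $(1,0)$, so we assume
$a>0$ from now on.

Step 2 (continuation). Take $h=e^{a\sigma}$ and put
\[
y=z(1-z)^{-b},\qquad\tilde R=(1-z)^aR,\qquad P=(1-z)p .
\]
Then $y=q|t|^{-b}$, $\rho=|t|^{-a}\tilde R(y)$, $S_q=P(y)/|t|$ and $U=b+2P$.
The equations (\ref{euler}) give
\begin{equation}\label{ode0}
y^\nu U\tilde R=\theta\int_0^yx^{\nu-1}\tilde R\,dx,\qquad
yUP'+P(1+P)=\tilde R' .
\end{equation}
Let a dot denote $y\partial_y$, and put $\Gamma=\tilde R/y$ and
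$L=y\tilde R'/\tilde R$. Then
\begin{equation}\label{ode}
\begin{aligned}
\dot U&=\theta-\nu U-UL,\\
(2\Gamma+U^2)L&=2P(1+P)-U(\nu U-\theta),\\
(2\Gamma+U^2)\dot U&=-2\Gamma(\nu U-\theta)-2UP(1+P).
\end{aligned}
\end{equation}
Since $a/d<\frac12$, we have $\tilde R'(0)<0$. By (\ref{ode0}),
$\theta/\nu<U<b$ for small $y>0$. By the last equation of (\ref{ode}),
$\dot U>0$ at $U=\theta/\nu$ and $\dot U<0$ at $U=b$. So $U$ stays in this
interval, where $-\frac12<P<0$ and $L$ is negative and bounded. The solution
therefore exists for all $y>0$, with $\tilde R$ positive and decreasing. By
analyticity, (\ref{sys}) holds on $[0,1)$.

Also $|\tilde R'|=\Gamma|L|\lesssim1$. Hence $\tilde R\geq\frac12$ on a fixed
interval $[0,y_0]$, and (\ref{ode0}) gives $U\tilde R\approx\theta$ on every fixed
bounded interval. Moreover $U\tilde R\leq\theta/\nu$ for all $y$.

Step 3 (the edge of the core). We claim that there is a fixed $Y$ with
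\begin{equation}\label{edge}
U\gtrsim1\ \text{ on }[Y,\infty),\qquad
\int_{y_0}^Y(2\tilde R+yU^2)^{-1/2}dy\lesssim1 .
\end{equation}
This is clear if $\theta\geq\nu b_d/4$. Otherwise, considering $U\leq b/2$ and
$U\geq b/2$ separately, we get $-(2\Gamma+U^2)L\geq c$. As $\Gamma\leq1/y$, there
are constants $Y_1\geq1$ and $u_1>0$ such that
\[
\dot U\gtrsim\frac{U}{2\Gamma+U^2}\gtrsim\frac1{\theta U^{-2}+U}
\qquad\text{when }y\geq Y_1,\ U\leq u_1 .
\]
Since $\int_{\theta/\nu}^{u_1}(\theta U^{-2}+U)\,dU\lesssim1$, the function $U$
reaches $u_1$ before a fixed $Y$ and stays above it afterwards. Next,
$-\tilde R'\geq c\tilde R/(2\tilde R+yU^2)$. Using $\tilde R$ as the variable
and $U\approx\theta/\tilde R$, we bound the integral in (\ref{edge}) by
\[
C\int_{c\theta}^1\big(\tilde R^{-1/2}+\theta\tilde R^{-2}\big)\,d\tilde R\lesssim1 .
\]

Step 4 (the tail). For $y\geq Y$, the function $X=-P$ satisfies
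\[
\dot X=\frac{\Gamma(\nu U-\theta)-UX(1-X)}{2\Gamma+U^2}\leq-cX+\frac Cy .
\]
So $X\lesssim y^{-c}$ for some $c>0$, and $L=-a/b+O(y^{-c})$. Hence
$\tilde R\approx\theta y^{-a/b}$ and $\Gamma\lesssim y^{-2/b}$. Now
$\dot X=-(b^{-1}+O(y^{-c}))X+O(y^{-2/b})$, which gives $X\lesssim y^{-1/b}$. Since
$1-z\approx y^{-1/b}$ here, we obtain $R\approx\theta$, $|p|\lesssim1$ and
$D\approx1$.

For $y\leq Y$ we have $1-z\approx1$ and $D\approx2\tilde R+yU^2$. Together with
$R+U^2\gtrsim(RU)^{2/3}$, these estimates give (a)--(c).
\end{proof}

Next we extend the profiles to complex $z$ and use $(j,B)$ as the unknowns.
Fix $\theta_0\in(0,d]$, and let $(j_0,B_0)$ be the values of $(j,B)$ on its
profile. For complex $z$, a star denotes the value of this profile at the real
point $\min(|z|,1)$.

\begin{lemma}\label{tube}
There are $c_1,c_2>0$ with the following properties. The profile extends
holomorphically to $Z=\{\operatorname{dist}(z,[0,1])<2c_1\theta_0\}$. On the
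complex domain
\begin{equation}\label{dom}
z\in Z,\quad|\theta-\theta_0|,\ |g|,\ |j-j_0(z)|<c_2\theta_0,\quad
|B-B_0(z)|<c_2\theta_0^{2/3},
\end{equation}
the relations (\ref{alg}) define $(R,p)$ as a holomorphic function of
$(z,\theta,g,j,B)$ that extends the profile. It satisfies
\begin{equation}\label{close}
|R/R_*-1|\leq\tfrac12,\quad|p-p_*|\leq U_*,\quad|U|\lesssim U_*,\quad
|D|\approx D_* .
\end{equation}
\end{lemma}

\begin{proof}
Take a real point $z_*\in[0,1)$ and write $R=R_*(1+x_1)$, $p=p_*+U_*x_2$. Let
$z-z_*$, $\theta-\theta_0$ and $g$ be at most $c\theta_0$. Since
$\theta_0\lesssim U_*$ and $\theta_0\lesssim D_*$, we have for $|x_i|\leq1$
\begin{align*}
j/j_*&=(1+x_1)(1+2(1-z_*)x_2)+O(c),\\
\frac{B-B_*}{D_*}&=\frac{(1-z_*)R_*}{D_*}x_1
-\frac{z_*U_*^2}{D_*}\big(x_2+(1-z_*)x_2^2\big)+O(c).
\end{align*}
All coefficients are bounded, and the linear part has determinant $-1$. The
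implicit function theorem gives a unique small solution $(x_1,x_2)$, with
uniform constants, when $j/j_*-1$ and $(B-B_*)/D_*$ are small. It satisfies
(\ref{close}), because the two terms of $D_*$ are nonnegative.

The profile solves $z(j/\theta_0)'+\nu j/\theta_0=F_1$ and $B'=(a-1)F_2$, and the
$F_i$ are bounded on the polydisc just found. We use Cauchy's existence theorem
away from $z=0$, and Step 1 above near $z=0$. This extends $(j_0,B_0)$ to discs of
radius $c\theta_0$ around all points of $[0,1)$, with $|j_0'|\lesssim\theta_0$ and
$|B_0'|\lesssim1$. In particular Lemma \ref{profile} holds up to $z=1$. By
uniqueness, the local inverses at nearby base points agree, and the lemma
follows.
\end{proof}

\section{Approximate solutions}

We now let $\theta$ depend on $\sigma$. With $\theta_0$ as above and
$x=|z|\in(0,2]$, define
\[
k(x)=(xD_*)^{-1/2},\qquad G(x)=\int_0^xk,\qquad
\omega(x)=\Big(\frac{x}{R_*+\theta_0^{2/3}}\Big)^{1/2}.
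\]
By Lemma \ref{profile},
\begin{equation}\label{weights}
k\gtrsim1,\qquad G(x)\lesssim\sqrt x\lesssim\omega(x)\lesssim\theta_0^{-1/3},
\qquad\omega(x')\lesssim\omega(x)\ \text{ for }x'\leq x .
\end{equation}
Differentiating (\ref{alg}) gives
\[
\frac{\partial(R,p)}{\partial(j,B)}=\frac1D
\begin{pmatrix}zU&2(1-z)R\\1-z&-U\end{pmatrix}.
\]
So on (\ref{dom}),
\[
|\partial_jF_1|\lesssim\frac{|z|(U_*+R_*)}{D_*},\quad
|\partial_BF_1|\lesssim\frac{R_*}{D_*},\quad
|\partial_jF_2|\lesssim\frac1{D_*},\quad
|\partial_BF_2|\lesssim\frac{U_*+R_*}{D_*}.
\]
Also $(\nu+1)\partial_\theta F_i=-R\,\partial_jF_i+zp\,\partial_BF_i$,
$\ \partial_gF_1=-(1-z)\partial_BF_1$ and $\partial_gF_2=1-(1-z)\partial_BF_2$.
Using $|z|U_*^2+R_*+\theta_0^{2/3}\lesssim D_*$, we obtain
\begin{equation}\label{der}
\begin{aligned}
|\partial_jF_1|+\omega|\partial_BF_1|+|\partial_\theta F_1|&\lesssim|z|k,
&\qquad|\partial_gF_1|&\lesssim1,\\
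|\partial_jF_2|+\omega|\partial_BF_2|+|\partial_\theta F_2|&\lesssim\omega k,
&|\partial_gF_2|&\lesssim k .
\end{aligned}
\end{equation}

Let $K$ be a large constant and $W=\sup_{\theta_0}e^{KG(2)}$. For
$\sigma_0\in\R$ and $1\leq\varrho\leq2$, put
\[
\Omega_\varrho=\big\{(\sigma,z):\
\operatorname{dist}(z,[0,1])<\varrho c_1\theta_0,\
|\sigma-\sigma_0|<\varrho We^{-KG(|z|)}\big\}.
\]

\begin{lemma}\label{ck}
There are $K,c_0>0$ such that the following holds. Let
$1\leq\varrho<\varrho'\leq2$. Let $\theta$ be holomorphic for
$|\sigma-\sigma_0|<4W$ and let $g$ be holomorphic on $\Omega_{\varrho'}$, with
\[
\eta:=\sup|\theta/\theta_0-1|\leq c_0,\qquad
\eta':=\theta_0^{-1}\sup|g|\leq c(\varrho,\varrho').
\]
Then (\ref{sys}) has a holomorphic solution on $\Omega_\varrho$ with values in
(\ref{dom}), and
\begin{equation}\label{ckbound}
\theta_0^{-1}|j-j_0|+\theta_0^{-2/3}|B-B_0|\leq C\eta+C(\varrho,\varrho')\eta' .
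\end{equation}
If $g$ depends holomorphically on a parameter, so does the solution.
\end{lemma}

\begin{proof}
For $f=\sum_lf^{(l)}(z)(\sigma-\sigma_0)^l$, let
\[
[f]=\sum_{l\geq0}\sup_{z\neq0}\big(\varrho We^{-KG(|z|)}\big)^l|f^{(l)}(z)|,
\qquad\|f\|=[e^{-KG}f],
\]
with $z$ ranging over the projection of $\Omega_\varrho$. Then $[\,\cdot\,]$ is an
algebra norm that dominates the supremum on $\Omega_\varrho$. Moreover
$\|f\tilde f\|\leq[f]\,\|\tilde f\|$ and $[f]\leq W\|f\|$.

Suppose that
$|\tilde f^{(l)}(z)|\leq\int_0^{|z|}k(x)|f^{(l)}(xz/|z|)|\,dx$ for all $l$. Since
$\int_0^xke^{(l+1)KG}\leq e^{(l+1)KG(x)}/((l+1)K)$, we get term by term
\begin{equation}\label{gain}
\|\tilde f\|\leq K^{-1}\|f\|,\qquad
\|\partial_\sigma\tilde f\|\leq\frac{e^{KG(2)}}{KW}\|f\|\leq K^{-1}\|f\| .
\end{equation}

Write $j=j_0+\theta_0f_1$ and $B=B_0+\theta_0f_2$, with $f_1,f_2$ holomorphic.
Then (\ref{sys}) is a fixed point equation $f=\mathcal T(f)$. We use the norm
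$\|f_1\|+\|f_2/\omega\|$, on the ball of radius $c/W$.

For fixed $z$, divide each derivative in (\ref{der}) by its bound. The quotient
is a bounded holomorphic function of
$(\theta/\theta_0-1,\,g/\theta_0,\,f_1,\,f_2/\omega)$ on a polydisc of fixed
radius, because $\theta_0\omega\lesssim\theta_0^{2/3}$. On our ball these four
arguments are small in $[\,\cdot\,]$. Expanding in power series, we see that the
quotients are bounded in $[\,\cdot\,]$, independently of $K$. Hence the
differences at two points of the ball satisfy
\[
\Big\|\frac{\delta F_1}{\theta_0|z|k}\Big\|+
\Big\|\frac{\delta F_2}{\theta_0\omega k}\Big\|
\lesssim\|\delta f_1\|+\|\delta f_2/\omega\| .
\]
Both $\tilde f=\A(|z|kf)$ and $\tilde f=c\,\omega^{-1}\I(\omega kf)$ satisfy the
hypothesis of (\ref{gain}), the latter by (\ref{weights}). So $\mathcal T$ has
Lipschitz constant $C/K$. We fix $K$ so that $C/K\leq\frac12$.

It remains to bound $\mathcal T(0)$, which vanishes if $\theta=\theta_0$ and
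$g=0$. The change of $\theta$ inside $F_i$ contributes $O(\eta)$ by the same
argument. The change of the coefficients $\theta$ and $a$ in (\ref{sys})
contributes $O(\eta)$, since $|\A F_1|\lesssim1$ and $|\I F_2|\lesssim\omega$. By
(\ref{der}) and (\ref{weights}), the function $g$ changes $\A F_1$ and
$\omega^{-1}\I F_2$ by $O(\theta_0\eta')$ on $\Omega_{\varrho'}$. By Cauchy's
estimates in $\sigma$, its contribution is at most $C(\varrho,\varrho')\eta'$.
The contraction principle gives the solution and (\ref{ckbound}). The iterates
converge uniformly, which gives the last assertion.
\end{proof}

We will use two more facts.

\emph{Uniqueness.} A holomorphic solution of (\ref{sys}) near $(\sigma_0,0)$
with $R\neq0$ is determined by $\theta$ and $g$. Indeed, suppose that the Taylor
coefficients of $R,p$ in $z$ are known below order $l$. The second equation
gives $B$, and hence $R$, to order $l$. The first equation then gives $j$, and
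hence $p$, to order $l$. This recursion also shows that real data give real
solutions. It shows as well that if two holomorphic families $g(\mu)$ agree
modulo $\mu^i$, then so do the solutions.

\emph{Cauchy estimates.} We have $k(x)\lesssim x^{-1/2}+\theta_0^{-1/3}$, so $G$
varies by $O(\sqrt c)$ over a distance $c\theta_0$. Thus every point of
$\Omega_\varrho$ is the center of a polydisc in $\Omega_{\varrho'}$ with radii
$(c,c\theta_0)$, where $c=c(\varrho,\varrho')$. On passing to the smaller domain,
$\partial_\sigma$ costs $O(1)$ and $\partial_z$ costs $O(\theta_0^{-1})$.

Now we choose
\begin{equation}\label{theta}
\begin{gathered}
\theta(\sigma)=d\big(1-\exp(-e^{-\kappa\sigma})\big),\\
h=\exp\int_{-\infty}^\sigma a,\qquad S_0=-\tau+\int_{-\infty}^\sigma\tau(h-1).
\end{gathered}
\end{equation}
On the strip $|\operatorname{Im}\sigma|\leq1/\kappa$ we have
$|\theta'/\theta|\lesssim\kappa$. Fix $0<\kappa\leq b_d/1100$ so small that
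$4\kappa W\leq1$ and that Lemma \ref{ck} applies with $\theta_0=\theta(\sigma_0)$
for every real $\sigma_0$. From now on constants may depend on $\kappa$. As
$\operatorname{Re}\sigma\to-\infty$ in the strip, $a$ decays faster than any
exponential. For $\sigma\geq0$,
\begin{equation}\label{scales}
\theta\approx e^{-\kappa\sigma},\qquad\Lambda\approx e^{-b_d\sigma},\qquad
\tau h\approx e^{(1-b_d)\sigma},\qquad h\Lambda^\nu\approx1 .
\end{equation}
Since $d\geq2$, we have $b_d\leq1$. Therefore $\tau h\gtrsim1$ on $\R$.

For small $\e>0$, define $\sigma_1$ and $t_1$ by
\[
e^{-\kappa\sigma_1}=\e^{5/9},\qquad t_1=-e^{-\sigma_1}.
\]
On $\{t\leq t_1\}$ we have $\sigma\leq\sigma_1$, and so $\theta\gtrsim\e^{5/9}$.
Below, implicit constants may also depend on $N$ and on orders of
differentiation and decay.

\begin{lemma}\label{app}
Let $N\in\mathbb N$ and let $\e$ be small. For $\mu\in[\e^2,2\e^2]$ there are
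radial functions $\rho\gtrsim\e$ and $S$ on $\{t\leq t_1\}$, smooth in
$(t,x,\mu)$, that solve the first equation of (\ref{madelung}) exactly. Put
\[
e=S_t+\tfrac12|\nabla S|^2-\rho-\mu\frac{\Delta\sqrt\rho}{2\sqrt\rho},\qquad
\ell=\partial_\mu\ln\rho .
\]
There are constants $C_k$, independent of $N$, such that:

i) For all $k,l$, the derivatives of order at most $k$ of $\rho-1$ and $S-t$ are
$O(\e^{-C_k}\langle t,x\rangle^{-l})$, and those of $e$ are
$O(\e^{N/3-C_k}\langle t,x\rangle^{-l})$. For $\rho-1$ and $S-t$, the factor
$\e^{-C_k}$ can be omitted where $\sigma\leq0$.

ii) $\mu|\ell|+\mu^{3/2}\rho^{-1/2}|\nabla\ell|
+\mu\rho^{-1/2}|\nabla\partial_\mu S|\lesssim\e^{1/18}$.

iii) $\rho=hR$ and $S_q=p/\tau$, where $R\approx R_{\theta(\sigma)}(z)$ and
$|p-p_{\theta(\sigma)}(z)|\leq U_{\theta(\sigma)}(z)$.
\end{lemma}

\begin{proof}
With $\psi=\ln(hR)$, let
\[
Q[R]=\frac{\Delta\sqrt\rho}{2h\sqrt\rho}
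=\frac{2q\psi_{qq}+d\psi_q+q\psi_q^2}{4h}.
\]
By (\ref{fields}), this is $(\tau h)^{-2}$ times a polynomial in derivatives of
$\ln R$. Each term has at most two derivatives in total, and the coefficients
are bounded and holomorphic. It vanishes when $a\equiv0$ and $R\equiv1$. If
(\ref{close}) holds on $\Omega_{\varrho'}$, then $\ln R$ has bounded oscillation
on the polydiscs described above. So $|Q[R]|\lesssim\theta_0^{-2}$ on
$\Omega_\varrho$.

Fix $\sigma_0$ and let $\theta_0=\theta(\sigma_0)$. Put $g_0=0$. Given $g_i$, let
$(R_i,p_i)$ be the solution from Lemma \ref{ck}, and put $g_{i+1}=\mu Q[R_i]$. We
do this for $0\leq i\leq N$, decreasing $\varrho$ slightly at each step. The
hypothesis on $g_i$ holds for all complex $\mu$ with $|\mu|<c_N\theta_0^3$. By
the uniqueness recursion and induction, $g_{i+1}-g_i$ vanishes to order $i+1$ at
$\mu=0$. The Schwarz lemma gives
\begin{equation}\label{res}
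|g_{N+1}-g_N|\lesssim(|\mu|/\theta_0^3)^{N+1}\sup(|g_N|+|g_{N+1}|).
\end{equation}
For $\mu\in[\e^2,2\e^2]$ and $\sigma_0\leq\sigma_1$ we have
$\mu/\theta_0^3\lesssim\e^{1/3}$. By uniqueness, the functions $(R_N,p_N)$ for
different $\sigma_0$ patch to a real solution $(R,p)$ on
$\{\sigma\leq\sigma_1\}$. We define $\rho,S$ as in Section 2. Then (\ref{euler})
gives the continuity equation and $e=h(g_N-g_{N+1})$. Part iii) is
(\ref{close}), and it gives $\rho\gtrsim h\theta\gtrsim\e$.

For $\sigma_0$ near $-\infty$ we may also run the construction with
$\theta_0=d$, and by uniqueness we get the same functions. Now the profile is
$(1,0)$. By (\ref{ckbound}) and induction,
\[
|R_i-1|+|p_i|+|g_{i+1}|\lesssim\sup_{|\sigma-\sigma_0|<4W}|a|,
\]
which is smaller than any power of $1/\tau$. We have
$S-t=(S_0+\tau)+\tau(h\I F_2-z)$ and $\langle t,x\rangle\approx1+\tau$. This,
(\ref{res}) and the Cauchy estimates prove i) for $\sigma\leq0$. For
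$0\leq\sigma\leq\sigma_1$, the quantities $\tau^{-1},\Lambda^{-1},h,\theta^{-1}$
are bounded by fixed powers of $\e^{-1}$. So i) follows there from
(\ref{fields}), (\ref{res}) and the Cauchy estimates.

Finally, Cauchy's estimates in $\mu$ give
\[
|\ell|\lesssim\theta^{-3},\qquad|\nabla\ell|\lesssim\Lambda^{-1/2}\theta^{-4},
\qquad|\nabla\partial_\mu S|=r|\partial_\mu p|/\tau\lesssim h^{1/2}\theta^{-3}.
\]
So the three terms in ii) are bounded by multiples of $\mu\theta^{-3}$,
$\mu^{3/2}\theta^{-9/2}(\tau h)^{-1}$ and $\mu\theta^{-7/2}$. These are
$O(\e^{1/3})$, $O(\e^{1/2})$ and $O(\e^{1/18})$ respectively.
\end{proof}

\section{Estimates for the linearized equation}

Let $t_0=-1/\e$, $I=(t_0,t_1)$ and $\hbar=\sqrt\mu$. The function
$u_\mu=\sqrt\rho\,e^{i(S-t)/\hbar}$ satisfies
\begin{equation}\label{uapp}
i\hbar\partial_tu_\mu+\tfrac\mu2\Delta u_\mu+(|u_\mu|^2-1+e)u_\mu=0 .
\end{equation}
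We study the real-linear operator
\[
H_\mu w=i\hbar\partial_tw+\tfrac\mu2\Delta w+(2\rho-1+e)w+u_\mu^2\bar w .
\]
It is symmetric for the real $L^2$ pairing $\langle\cdot,\cdot\rangle$. We write
$\|\cdot\|_k$ for the norm of $L^2(I;H^k)$. A test function is an element of
$C_c^\infty(I\times\R^d)$. The notation $A\pl B$ means $A\lesssim\e^{-C}B$ with
an exponent $C$ \emph{independent of $N$}.

We have $\hbar^{-1}H_\mu=i\partial_t-\mathcal L$ with
$\mathcal L=-\frac\hbar2\Delta+\mathcal V(t,x)$, where $\mathcal V$ is a
symmetric real $2\times2$ matrix. By Lemma \ref{app}, $\mathcal V$ and each of
its derivatives are $\pl1$.

\begin{lemma}\label{dim}
For test functions $w$ and $k\geq2$,
\begin{equation}\label{boot}
\|w\|_k+\|\partial_tw\|_{k-2}\pl\|w\|_0+\|H_\mu w\|_k .
\end{equation}
Moreover, there is $C_1$ independent of $N$ such that every real vector space of
test functions on which $\|H_\mu w\|_3\leq\e^{C_1}\|w\|_0$ has dimension $\pl1$.
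\end{lemma}

\begin{proof}
Let $f=\hbar^{-1}H_\mu w$. Pairing in $x$ only, we have
\[
\frac d{dt}\langle\mathcal Lw,w\rangle
=\langle\mathcal V_tw,w\rangle-2\langle\mathcal Lw,if\rangle .
\]
Integrating twice in $t$ gives $\|w\|_1^2\pl\|w\|_0^2+\|w\|_1\|f\|_1$, so
$\|w\|_1\pl\|w\|_0+\|f\|_1$. Apply this to $\partial^\alpha w$ with
$|\alpha|=k-1$, and use $\|[\partial^\alpha,\mathcal V]w\|_1\pl\|w\|_{k-1}$.
Induction and the equation then give (\ref{boot}).

Let $H_\infty$ be the operator with $u_\mu=1$ and $e=0$. For scalar
$y\in C_c^\infty(I)$ and every $\lambda\in\mathbf C$, we have
$\|y\|_{L^2}\leq|I|\,\|y'-\lambda y\|_{L^2}$. This follows by integrating from
the left or from the right, according to the sign of
$\operatorname{Re}\lambda$. Take the Fourier transform in $x$ of the real and
imaginary parts of $w$, and put the resulting $2\times2$ matrix in triangular
form by a unitary change of basis. We obtain $\|w\|_0\pl\|H_\infty w\|_2$.

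Apply this to $w$ times a smooth cut-off that vanishes for $|x|\leq\bar r$ and
equals $1$ for $|x|\geq2\bar r$. The commutator and the term $H_\infty-H_\mu$
each gain a factor $1/\bar r$. So
\[
\|w\|_0\pl\|w\|_{L^2(I\times\{|x|\leq2\bar r\})}+\|H_\mu w\|_2
+\bar r^{-1}\|w\|_3 .
\]
By (\ref{boot}), the last term can be absorbed for some $\bar r\pl1$. If $C_1$ is
large, then on the given space
\[
\|w\|_{H^1(I\times\R^d)}\pl\|w\|_{L^2(I\times[-2\bar r,2\bar r]^d)} .
\]
Cut the last set into boxes with sides at most $\e^C$. If $C$ is large,
Poincar\'e's inequality shows that an element with zero mean on every box
vanishes. The number of boxes is $\pl1$.
\end{proof}

To compare different values of $\mu$, write $w=u_\mu(n/2+i\phi/\hbar)$ with
$\xi=(n,\phi)$ real. Let $D_t=\partial_t+\nabla S\cdot\nabla$. By (\ref{uapp}),
$H_\mu w=-\rho^{-1}u_\mu(f_1+i\hbar f_2/2)$, where $(f_1,f_2)=\HH_\mu\xi$ is
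given by
\begin{equation}\label{hyd}
f_1=\rho D_t\phi-\tfrac\mu4\operatorname{div}(\rho\nabla n)-\rho^2n,\qquad
f_2=-\rho D_tn-\operatorname{div}(\rho\nabla\phi).
\end{equation}
These substitutions change Sobolev norms by factors $\pl1$, so Lemma \ref{dim}
holds for $\HH_\mu$ too. By the continuity equation, $\HH_\mu$ is symmetric. Its
quadratic form is
\[
\mathfrak b_\mu(\xi,\xi)=\iint\rho\Big(2nD_t\phi+|\nabla\phi|^2
+\frac\mu4|\nabla n|^2-\rho n^2\Big).
\]
Let $\mathfrak b'_\mu=\partial_\mu\mathfrak b_\mu$.

\begin{lemma}\label{mono}
There is $C_2$ independent of $N$ such that every test function with
$\|\HH_\mu\xi\|_0\leq\e^{C_2}\|\xi\|_0$ satisfies
$\|\xi\|_0^2\pl\mathfrak b'_\mu(\xi,\xi)$.
\end{lemma}

\begin{proof}
Let $f=\HH_\mu\xi$, and put
\[
E_1=\frac\mu4\iint\rho|\nabla n|^2,\qquad
E_2=\iint\big(\rho|\nabla\phi|^2+\rho^2n^2\big).
\]
Pairing (\ref{hyd}) with $(n,-\phi)$ gives $|E_1-E_2|\leq\|f\|_0\|\xi\|_0$. Next,
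\begin{align*}
\mu\mathfrak b'_\mu(\xi,\xi)=E_1&+\mu\iint\ell\rho\Big(2nD_t\phi+|\nabla\phi|^2
+\frac\mu4|\nabla n|^2-2\rho n^2\Big)\\
&+2\mu\iint\rho n\,\nabla\partial_\mu S\cdot\nabla\phi .
\end{align*}
By the first equation of (\ref{hyd}),
\[
\iint\ell\rho nD_t\phi=\iint\Big(\ell nf_1+\ell\rho^2n^2
-\frac\mu4\rho\nabla(\ell n)\cdot\nabla n\Big).
\]
So Lemma \ref{app} ii) and the Cauchy--Schwarz inequality give, for small $\e$,
\begin{align*}
\mu\mathfrak b'_\mu(\xi,\xi)&\geq E_1-C\e^{1/18}(E_1+E_2)-C\|f\|_0\|\xi\|_0\\
&\geq\tfrac14(E_1+E_2)-C\|f\|_0\|\xi\|_0 .
\end{align*}
Clearly $\|n\|_0^2\pl E_2$. Moreover,
\[
\frac d{dt}\int\rho\phi^2=2\int\phi(f_1+\rho^2n)
-\frac\mu2\int\rho\nabla n\cdot\nabla\phi ,
\]
which gives $\|\phi\|_0^2\pl E_1+E_2+\|f\|_0^2$. For $C_2$ large, the terms
containing $f$ are absorbed.
\end{proof}

\begin{lemma}\label{good}
For each small $\e$ there is $\mu\in[\e^2,2\e^2]$ such that
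$\|w\|_0\pl\|H_\mu w\|_5$ for all test functions $w$.
\end{lemma}

\begin{proof}
Let $\mu_0=\e^2$, and let $J\pl1$ be an integer larger than the dimension bound
of Lemma \ref{dim} for $\HH_{\mu_0}$. Put $\eta=\e^\beta$ and
$\mu_i=\mu_0+i\eta$ for $1\leq i\leq J$. The exponent $\beta$ will be large and
independent of $N$. The exponents hidden in $\pl$ below do not depend on
$\beta$.

It suffices to find $i$ such that $\|\HH_{\mu_i}\xi\|_5\geq\eta^2\|\xi\|_0$ for
all test functions. Suppose instead that for each $i$ there is $\xi_i$ with
$\|\xi_i\|_0=1$ and $\|\HH_{\mu_i}\xi_i\|_5<\eta^2$. By (\ref{boot}),
$\|\xi_i\|_5+\|\partial_t\xi_i\|_3\pl1$. Hence
$\|\HH_{\mu_0}\xi_i\|_3\pl\eta$, and Lemma \ref{mono} gives
$1\pl\mathfrak b'_{\mu_0}(\xi_i,\xi_i)$. For $i\neq l$, symmetry gives
\[
|\mathfrak b_{\mu_i}(\xi_i,\xi_l)-\mathfrak b_{\mu_l}(\xi_i,\xi_l)|\leq2\eta^2 .
\]
Divide by $|\mu_i-\mu_l|\geq\eta$. The mean value theorem and the bound on
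$\partial_\mu^2\mathfrak b_\mu$ give
$|\mathfrak b'_{\mu_0}(\xi_i,\xi_l)|\pl\eta$.

For large $\beta$, the matrix $\mathfrak b'_{\mu_0}(\xi_i,\xi_l)$ is therefore
dominated by its diagonal. So every $\xi=\sum c_i\xi_i$ with $c\in\R^J$
satisfies
\[
|c|^2\pl\mathfrak b'_{\mu_0}(\xi,\xi)
\leq\|(\partial_\mu\HH)_{\mu_0}\xi\|_0\|\xi\|_0\pl|c|\,\|\xi\|_0 .
\]
Thus the $\xi_i$ span a space of dimension $J$ on which
$\|\HH_{\mu_0}\xi\|_3\pl\eta\|\xi\|_0$. For large $\beta$ this contradicts
Lemma \ref{dim}.
\end{proof}

We fix this $\mu$. By duality we can now solve $H_\mu y=f$ with a loss of
derivatives. The next lemma removes the loss.

\begin{lemma}\label{inverse}
For each integer $k\geq1$ there is a real-linear operator
$\mathcal G:L^2(I;H^k)\to C(\bar I;H^k)$ with norm $\pl1$, which preserves radial
symmetry and satisfies $H_\mu\mathcal Gf=f$.
\end{lemma}

\begin{proof}
Step 1 (a weak solution). By Lemma \ref{good}, the functional
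$H_\mu w\mapsto\langle f,w\rangle$ is bounded for the norm $\|\cdot\|_5$. The
Riesz theorem gives $y$, linear in $f$, with $H_\mu y=f$ and
$\|y\|_{-5}\pl\|f\|_0$. That is, $\partial_ty+i\mathcal Ly=F:=-if/\hbar$. By this
equation, $y\in C(\bar I;H^{-7})$ with norm $\pl\|f\|_0$.

Step 2 (a damped flow). Choose $1\leq A\pl1$ that bounds $|\mathcal V|$ and
$|\mathcal V_t|$. Let $\pi_0$ be the projection on frequencies at most
$\lambda_0$, where $\lambda_0^2=20A^2|I|/\hbar$. Let $\mathcal U(t,t')$ be the
propagator of
\begin{equation}\label{damped}
\partial_tw+i\mathcal Lw+5A\pi_0w=0 .
\end{equation}
It exists on every $H^l$, since (\ref{damped}) is a bounded perturbation of the
free equation. We claim that
\begin{equation}\label{U}
\|\mathcal U(t,t')\|_{H^l\to H^l}\pl1\qquad\text{for }t\geq t',\
l\in\mathbb Z\setminus\{0\}.
\end{equation}
In this step, norms and pairings are those of $L^2(\R^d)$. Let
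\[
\mathcal E=\langle\mathcal Lw,w\rangle+2A\|w\|^2
\geq\tfrac\hbar2\|\nabla w\|^2+A\|w\|^2 .
\]
Then
\begin{align*}
\mathcal E'&=\langle\mathcal V_tw,w\rangle-4A\langle w,i\mathcal Vw\rangle
-10A\langle(\mathcal L+2A)w,\pi_0w\rangle\\
&\leq5A^2\|w\|^2-10A^2\big(\|\pi_0w\|^2-\|\pi_0w\|\,\|(1-\pi_0)w\|\big)\\
&\leq10A^2\|(1-\pi_0)w\|^2\leq\mathcal E/|I| .
\end{align*}
This proves (\ref{U}) for $l=1$. For $l>1$ we commute derivatives as in Lemma
\ref{dim} and use Duhamel's formula. If $\tilde w$ solves (\ref{damped}) with the
opposite sign of the damping, then it obeys the same bounds backward in time,
and $\langle iw,\tilde w\rangle$ is constant. Duality gives (\ref{U}) for $l<0$.

Step 3 (removing high frequencies). Let $\pi_1$ be the projection on
frequencies at most $\lambda_1\geq1$. Put
$v=\mathcal U(t,t_0)(1-\pi_1)y(t_0)$ and $w=y-v$. Then
\[
w(t)=\mathcal U(t,t_0)\pi_1y(t_0)
+\int_{t_0}^t\mathcal U(t,t')(F+5A\pi_0y)(t')\,dt' .
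\]
So $\sup_t\|w\|_{H^k}\pl\lambda_1^{k+7}\|F\|_k$. Also
$\partial_tw+i\mathcal Lw=F+5A\pi_0v$, and
\[
\|5A\pi_0v\|_k\pl\sup_t\|v\|_{H^{-8}}\pl\lambda_1^{-1}\|F\|_k .
\]
For some $\lambda_1\pl1$ this error is at most $\frac12\|F\|_k$. A Neumann series
gives an exact right inverse, and we average it over rotations.
\end{proof}

\begin{corollary}\label{exact}
Let $s>d/2$ be an integer. If $N$ is large and then $\e$ is small, the equation
(\ref{hnls}) with this $\mu$ has a radial solution $u\in C(\bar I;1+H^s)$ such
that
\[
\sup_{t\in I}\|u-u_\mu\|_{H^s}\leq\e^{N/4}.
\]
\end{corollary}

\begin{proof}
By (\ref{uapp}), $u_\mu+w$ solves (\ref{hnls}) if
\[
w=\mathcal G\big(eu_\mu+ew-\bar u_\mu w^2-2u_\mu|w|^2-|w|^2w\big).
\]
Consider the ball of radius $\e^{N/4}$ in $C(\bar I;H^s_{\rm rad})$. There the
right side has norm $\pl\e^{N/3}$ and Lipschitz constant $\pl\e^{N/4}$. The hidden
exponents do not depend on $N$, so for large $N$ it is a contraction of the ball.
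\end{proof}

\section{A blow-up criterion on a constant background}

We fix smooth functions of $r\geq0$ with values in $[0,1]$. The function $\chi$
is nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The
function $\zeta$ equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. Take
$0\leq\varphi\in C_c^\infty(2,4)$ with $\int\varphi=\int_0^\infty(1-\chi^2)$, and
define $\Phi_1$ by
\[
\Phi_1''=1-\chi^2-\varphi,\qquad\Phi_1(0)=\Phi_1'(0)=0 .
\]
Then $\Phi_1=r^2/2$ on $[0,1]$, $\ 0\leq\Phi_1'\leq r$, and $\Phi_1$ is constant
on $[4,\infty)$. For $r_0\ll r_1$ let
$\Phi(r)=r_0^2\Phi_1(r/r_0)\zeta(r/r_1)$.

Let $u\in1+H^s$, $s>d/2+2$, be a radial solution of (\ref{hnls}). In this
section $\rho=|u|^2$. Put
\[
V=\int\Phi\rho,\qquad Y=\|u-\chi\|_{L^2},\qquad
E=\int\big(\hbar^2|\nabla u|^2-(\rho-1)^2\big).
\]
The energy $E$ is conserved, and
$V'=\hbar\int\nabla\Phi\cdot\operatorname{Im}(\bar u\nabla u)$.

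\begin{lemma}\label{virial}
There is $c_*>0$ such that the following holds for small $\e$ and
$\e\leq\hbar\leq2\e$. Suppose that
\begin{equation}\label{param}
\e\leq m\leq1,\quad\Pi\geq\e,\quad r_1\leq\tfrac13,\quad r_0\leq\e^5r_1,\quad
m^4\leq c_*\e^2r_0^{2d-4}\Pi^2 .
\end{equation}
If at some time
\begin{equation}\label{crit}
|E|<1,\qquad Y<\e^{-1},\qquad V<mr_0^2,\qquad V'<-\Pi,
\end{equation}
then $u$ blows up within a further time $T=4mr_0^2/\Pi\leq4\e^9$.
\end{lemma}

\begin{proof}
Call the initial time $0$, and suppose that $u$ exists on $[0,T]$. We work on
the maximal subinterval $[0,T']$ on which $V\leq2mr_0^2$ and $Y\leq2/\e$. There
\begin{equation}\label{annulus}
\int_{r_0\leq r\leq2r_1}\rho\leq4m .
\end{equation}
The virial identity gives
\[
V''=\nu E-\hbar^2\int(\nu-\Phi'')|u_r|^2
+\int\Big(\nu(\rho-1)^2-\frac{\Delta\Phi}2\rho^2\Big)
-\frac{\hbar^2}4\int\rho\,\Delta^2\Phi .
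\]
Let $\alpha=\chi(r/r_0)$ and $\mathcal K(t)=\hbar^2\int\alpha^2|u_r|^2$. Since
$\nu\geq1$ and $r_0\ll r_1$, we have $\nu-\Phi''\geq\alpha^2/2$. Since $\alpha$ is
nondecreasing, $1-\Phi'/r=r^{-1}\int_0^r\alpha^2\leq\alpha^2$ for $r\leq2r_0$.
Hence $\nu-\Delta\Phi/2\lesssim\alpha^2$ everywhere. We conclude that
\begin{equation}\label{V2}
V''\leq-\frac{\mathcal K}2+C\Big(1+\int_{r\leq r_1}\alpha^2\rho^2
+\int_{r\geq r_1}(\rho-1)^2+\frac{\e^2m}{r_0^2}+\frac1{r_1^2}\Big).
\end{equation}

We use the radial Sobolev inequality
\[
\sup_{r\geq\bar r}|f|^2\lesssim\bar r^{\,1-d}\|f\|_{L^2(r\geq\bar r)}
\|f_r\|_{L^2(r\geq\bar r)} .
\]
Take $f=\alpha\zeta(2r/r_1)u$ and $\bar r=r_0$. By (\ref{annulus}),
\[
\int_{r\leq r_1}\alpha^2\rho^2\lesssim m^{3/2}r_0^{1-d}
\big(\e^{-1}\sqrt{\mathcal K}+\sqrt m/r_0\big).
\]
Next take $f=u-\chi$ and $r_1\leq\bar r\leq1$. Since
$(\rho-1)^2\lesssim1_{r\leq2}+|f|^2+|f|^4$, we get
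\begin{equation}\label{outer}
\int_{r\geq\bar r}(\rho-1)^2\lesssim\e^{-4}\bar r^{\,1-d}(1+\sqrt{\mathcal K}).
\end{equation}
Put $F=m^3\e^{-2}r_0^{2-2d}$. By (\ref{param}), $F$ dominates $m^2r_0^{-d}$,
$\e^2mr_0^{-2}$ and $\e^{-8}r_1^{2-2d}$. So (\ref{V2}) and Young's inequality give
\[
V''\leq-\mathcal K/4+CF .
\]
If $c_*$ is small, then $CFT\leq\Pi$. Integrating twice, we find
\begin{equation}\label{V3}
V(t)+\frac14\int_0^t(t-t')\mathcal K(t')\,dt'\leq mr_0^2-\frac{\Pi t}2,
\qquad0\leq t\leq T' .
\end{equation}
This improves the bound on $V$.

To improve the bound on $Y$, note that $f=u-\chi$ solves
\[
i\hbar f_t+\tfrac\mu2\Delta f+(\rho-1)f=-\tfrac\mu2\Delta\chi-(\rho-1)\chi .
\]
By (\ref{outer}) with $\bar r=1$, this gives
$Y'\lesssim\e^{-3}(1+\mathcal K^{1/4})$. By H\"older's inequality and (\ref{V3}),
\[
\int_0^t\mathcal K^{1/4}\leq\Big(\int_0^t(t-t')\mathcal K\,dt'\Big)^{1/4}
\Big(\int_0^t(t-t')^{-1/3}dt'\Big)^{3/4}\lesssim\sqrt t .
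\]
So $Y\leq\e^{-1}+C\e^{-3}\sqrt T<2/\e$. Therefore $T'=T$, and (\ref{V3}) gives
$V(T)<0$. This is impossible, since $\Phi\geq0$.
\end{proof}

\section{Strong instability}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N$ large, with $N>15/\gamma$. For small $\e$, let $\mu$ and $u$ be as in
Corollary \ref{exact}. We show that (\ref{crit}) holds at $t=t_1$.

Step 1 (choice of the scales). Let $\lambda=\Lambda(\sigma_1)^{1/2}$. By
(\ref{scales}) and the choice of $\kappa$,
\[
\lambda\approx\e^{5b_d/(18\kappa)},\qquad\lambda\leq\e^{300},\qquad
(\tau h)(\sigma_1)\approx\lambda^{1-\nu}.
\]
Put $r_0=\lambda^{\gamma_0}$, $r_1=\lambda^{\gamma_1}$ and
$\Pi=c_3\lambda^{1-\nu}$. Here $c_3>0$ is a small constant, and
\[
(\gamma_0,\gamma_1,m)=
\begin{cases}
(49/50,\ 24/25,\ \e^{13/25})&\text{if }d=2,\\
(1/3,\ 1/6,\ 1)&\text{if }d\geq3.
\end{cases}
\]
Then $r_0/r_1\leq\e^6$ and $\lambda/r_0\leq\e^6$. The ratio
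$m^4/(\e^2r_0^{2d-4}\Pi^2)$ is $O(\e^{2/25})$ for $d=2$, and
$O(\e^{-2}\lambda^{(d-2)/3})$ for $d\geq3$. So (\ref{param}) holds for small
$\e$.

Step 2 (the approximate solution at time $t_1$). The slice $t=t_1$ is
parametrized by $\sigma\leq\sigma_1$, with
\[
1-z=e^{\sigma-\sigma_1},\qquad dq=-\Lambda(1-z+bz)\,d\sigma .
\]
By (\ref{scales}), after integration over the angles we have for $\sigma\geq0$
\begin{equation}\label{slice}
\rho\,dx\approx z^{\nu-1}R\,d\sigma,\qquad x\cdot\nabla S=2\tau h\,zp .
\end{equation}
We call $\{z\leq1-z_0\}$ the core. There $\sigma_1-\sigma\lesssim1$ and
$r\lesssim\lambda$, so $\Phi=r^2/2$. Lemma \ref{app} iii) and Lemma
\ref{profile} give the following.

\begin{itemize}
\item Outside the core, $R+R|p|\lesssim\theta$.
\item In the core, $R\lesssim1$ and $Rp\leq RU_\theta\lesssim\theta$.
\item For $z\leq z_0$ we have $R\approx1$ and $U_\theta\lesssim\theta\ll1$. Since
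$2(1-z)p_\theta=U_\theta-b$, it follows that $p\leq-c$ there.
\end{itemize}

The radius $3r_1$ corresponds to $\sigma_2=\gamma_1\sigma_1+O(1)$, and
$\int_{\sigma_2}^\infty\theta\,d\sigma\lesssim\e^{5\gamma_1/9}$. For $d=2$ the
last exponent is $8/15>13/25$. Thus for $u_\mu$,
\[
V\lesssim\lambda^2+r_0^2\e^{5\gamma_1/9}=o(mr_0^2).
\]
Moreover $|\Phi'/r|\leq1$, and $\tau h\lesssim\lambda^{1-\nu}$ on
$[\sigma_2,\sigma_1]$. So for a suitable $c_3$,
\[
V'=\int\frac{\Phi'}r\,\rho\,x\cdot\nabla S\,dx
\leq\lambda^{1-\nu}\big(-c+C\e^{5\gamma_1/9}\big)\leq-2\Pi .
\]
The set $\{\sigma\geq0\}$ is bounded uniformly in $\e$, and by (\ref{slice}) it
carries mass $O(1)$. On $\{\sigma\leq0\}$ we use
$|u_\mu-1|\lesssim|\rho-1|+(|S-t|/\e)^{1/2}$ and Lemma \ref{app} i). This gives
$Y\lesssim\e^{-1/2}$.

Step 3 (the exact solution). Replacing $u_\mu$ by $u$ changes $V$, $V'$ and $Y$
by amounts $\pl\e^{N/4}$. For large $N$ these are negligible, because
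$r_0^{-1}\pl1$. At $t_0=-1/\e$, Lemma \ref{app} i) shows that $u_\mu-1$ is
smaller in $H^s$ than any power of $\e$. Hence
$\|u(t_0)-1\|_{H^s}<2\e^{N/4}$, and in particular $|E|<1$. So $u$ satisfies
(\ref{crit}) at $t_1$.

All these inequalities are strict. By continuous dependence on $[t_0,t_1]$,
they hold for all radial data in an $H^s$ neighborhood of $u(t_0)$. This
neighborhood contains elements of $1+C_c^\infty$. By Lemma \ref{virial}, all
these solutions blow up before time $1$.

If $u$ is one of them, then $u(t_0+\hbar t,\hbar x)$ solves (\ref{nls}). Its
initial perturbation $w_0$ satisfies
\[
\|w_0\|_{H^s}\leq2\hbar^{-d/2}\e^{N/4}\leq\e^{N/5},\qquad
T^*(w_0)\leq(1+\e^{-1})/\hbar\leq2\e^{-2}.
\]
Taking $\e=\delta^{\gamma/3}$ completes the proof.
\end{proof}

\section{Application to general plane waves}

Consider the equation in its usual form
\begin{equation}\label{psi}
i\partial_t\psi+\tfrac12\Delta\psi+|\psi|^2\psi=0 .
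\end{equation}
For $d=2$ it describes a beam in a Kerr medium, with $t$ the distance of
propagation. This is the setting of \cite{BT}. For $d=3$ it describes an
attractive Bose--Einstein condensate. The plane waves are
\[
\psi_{A,k}=Ae^{i(k\cdot x+(A^2-|k|^2/2)t)},\qquad A>0,\ k\in\R^d .
\]
If $u$ solves (\ref{nls}), then $\psi_{A,k}(t,x)\,u(A^2t,A(x-kt))$ solves
(\ref{psi}). So Theorem \ref{main} gives the following.

\begin{corollary}
Let $d\geq2$. For every $A>0$, $k\in\R^d$, $s\geq0$ and $\delta>0$, there is
$w_0\in C_c^\infty(\R^d)$ with $\|w_0\|_{H^s}<\delta$ such that the solution of
(\ref{psi}) with data $Ae^{ik\cdot x}+w_0$ becomes unbounded in finite time.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BC} Berestycki, H.; Cazenave, T., \textit{Instabilit\'e des \'etats
stationnaires dans les \'equations de Schr\"odinger et de Klein--Gordon non
lin\'eaires}. C. R. Acad. Sci. Paris \textbf{293} (1981), 489--492.

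\bibitem{BT} Bespalov, V. I.; Talanov, V. I., \textit{Filamentary structure of
light beams in nonlinear liquids}. JETP Lett. \textbf{3} (1966), 307--310.

\bibitem{BM} Biondini, G.; Mantzavinos, D., \textit{Long-time asymptotics for
the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions
at infinity and asymptotic stage of modulational instability}. Comm. Pure Appl.
Math. \textbf{70} (2017), 2300--2365.

\bibitem{Chemin} Chemin, J.-Y., \textit{Le syst\`eme de Navier--Stokes
incompressible soixante dix ans apr\`es Jean Leray}. S\'emin. Congr. \textbf{9},
Soc. Math. France (2004), 99--123.

\bibitem{CS} Chen, G.; Su, Q., \textit{Nonlinear modulational instability of the
Stokes waves in 2d full water waves}. arXiv:2012.15071.

\bibitem{Fibich} Fibich, G., \textit{The nonlinear Schr\"odinger equation:
singular solutions and optical collapse}. Springer, 2015.

\bibitem{Glassey} Glassey, R. T., \textit{On the blowing up of solutions to the
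Cauchy problem for nonlinear Schr\"odinger equations}. J. Math. Phys.
\textbf{18} (1977), 1794--1797.

\bibitem{Grenier} Grenier, E., \textit{On the nonlinear instability of Euler and
Prandtl equations}. Comm. Pure Appl. Math. \textbf{53} (2000), 1067--1091.

\bibitem{JLL} Jin, J.; Liao, S.; Lin, Z., \textit{Nonlinear modulational
instability of dispersive PDE models}. Arch. Ration. Mech. Anal. \textbf{231}
(2019), 1487--1530.

\bibitem{KS} Klein, C.; Stoilov, N., \textit{Numerical study of the transverse
stability of the Peregrine solution}. arXiv:1911.00918.

\bibitem{LiuYang} Liu, B.; Yang, B., \textit{Finite-time blowup for focusing
nonlinear Schr\"odinger equations with $0<s_c\leq1/2$}. arXiv:2612.14554.

\bibitem{Liu} Liu, X., \textit{Finite-time blowup for the focusing mass-critical
NLS with negative energy}. arXiv:2612.38282.

\bibitem{MM} Malchiodi, A.; Montenegro, M., \textit{Boundary concentration
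phenomena for a singularly perturbed elliptic problem}. Comm. Pure Appl. Math.
\textbf{55} (2002), 1507--1568.

\bibitem{MRRS} Merle, F.; Rapha\"el, P.; Rodnianski, I.; Szeftel, J.,
\textit{On blow up for the energy super critical defocusing nonlinear
Schr\"odinger equations}. Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{Munoz} Mu\~noz, C., \textit{Instability in nonlinear Schr\"odinger
breathers}. arXiv:1608.08169.

\bibitem{OT} Ogawa, T.; Tsutsumi, Y., \textit{Blow-up of $H^1$ solution for the
nonlinear Schr\"odinger equation}. J. Differential Equations \textbf{92} (1991),
317--330.

\bibitem{SS} Sulem, C.; Sulem, P.-L., \textit{The nonlinear Schr\"odinger
equation: self-focusing and wave collapse}. Springer, 1999.

\bibitem{Talanov} Talanov, V. I., \textit{Self focusing of wave beams in
nonlinear media}. JETP Lett. \textbf{2} (1965), 138--141.

\bibitem{ZK} Zakharov, V. E.; Kuznetsov, E. A., \textit{Quasiclassical theory of
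three-dimensional wave collapse}. Sov. Phys. JETP \textbf{64} (1986), 773--780.

\bibitem{ZO} Zakharov, V. E.; Ostrovsky, L. A., \textit{Modulation instability:
the beginning}. Phys. D \textbf{238} (2009), 540--548.

\end{thebibliography}
\end{document}
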